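\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Hc}{\dot H^{1/2}}

\begin{document}
\title{Global radial solutions of the focusing $\dot H^{1/2}$-critical\\ Hartree equation are bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial $H^1$ solutions of arbitrary size to the focusing Hartree equation $i\partial_tu+\Delta u=-(|\cdot|^{-3}\ast|u|^2)u$ in dimension five. We prove that there is no infinite-time blow up: every forward global solution is bounded in $H^1$, and after an explicit time its critical $\dot H^{1/2}$ norm is bounded polynomially in the product of mass and energy. Conversely, the critical norm diverges at every finite blow-up time. It follows that finite-time blow up is always stable under radial perturbations, and that every global solution approaches a compact attractor once a free wave is subtracted.
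\end{abstract}

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{eq}
i\partial_tu+\Delta u=F(u):=-\Phi u,\qquad \Phi=|\cdot|^{-3}\ast|u|^2,\qquad u(0)=u_0\in H^1(\R^5).
\end{equation}
The rescaling $u\mapsto\lambda^2u(\lambda^2t,\lambda x)$ maps solutions to solutions and preserves the $\Hc$ norm. A \emph{solution} is a function in $C(I;H^1)$ which satisfies the Duhamel formula. We write
\[
K(t)=\|\nabla u(t)\|_2^2,\qquad W(t)=\frac12\int\Phi|u|^2\dd x,\qquad M=\|u\|_2^2,\qquad E=\frac12(K-W).
\]

\begin{theorem}[Local theory, \cite{Caz,GV,GW}]\label{local}
For $u_0\in H^1$ there is a unique solution with maximal life-span $(T_-,T_+)\ni0$. It has the following properties.
\begin{itemize}
\item (Conservation) $M$ and $E$ are constant. Radial symmetry and $H^k$ regularity persist.
\item (Blow up criterion) If $T_\pm$ is finite, then $K(t)\to\infty$ as $t\to T_\pm$.
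\item (Continuity) If $u_{0,n}\to u_0$ in $H^1$ and $I\subset(T_-,T_+)$ is compact, then the solutions $u_n$ exist on $I$ for large $n$ and converge to $u$ in $C(I;H^1)$.
\item (Scattering) The data whose solutions scatter forward in $H^1$ form an open set containing $0$.
\end{itemize}
\end{theorem}

The energy is not coercive, and no conserved quantity controls the critical norm. For this reason the large data theory usually assumes a bound on the solution. Following the work of Kenig and Merle \cite{KM} on the defocusing cubic NLS, Gao, Miao and Xu \cite{GMX} proved that a radial solution of \eqref{eq} is global and scatters if $\sup_t\|u(t)\|_{\Hc}$ lies below a variational constant. They asked whether global existence still holds below $\|\bar Q\|_{\Hc}$, where $e^{it}\bar Q$ is the ground state solitary wave. Behind this is a more basic question: which solutions satisfy an a priori bound at all?

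A complete description is known only at low energy. Gao and Wu \cite{GW} proved a dichotomy between scattering and blow up for $ME<M(\bar Q)E(\bar Q)$; see also Cao and Guo \cite{CG}. Arora and Roudenko \cite{AR} classified the radial solutions at the threshold. For the radial cubic NLS, Nakanishi and Schlag \cite{NS} went slightly above it. Special classes of data at higher energy are treated in \cite{DR,GaW}.

At general energies, the localized virial identity of Glassey \cite{Gl} and Ogawa--Tsutsumi \cite{OT} controls only time averages of $K$. It leaves room for global solutions with $\limsup_{t\to\infty}K(t)=\infty$. Such grow-up does occur for the mass-critical NLS (Martel and Rapha\"el \cite{MaR}). Whether it occurs between the mass-critical and energy-critical exponents is a well-known problem; see \cite{HR,GI}, and \cite{Y} for recent progress below the threshold. Accordingly, the large data asymptotic theorems of Tao \cite{T04,T07} and Jia \cite{J} assume a uniform $H^1$ bound. This is in contrast with Klein--Gordon and heat equations, for which a priori bounds on global solutions are classical in suitable ranges of exponents \cite{CazKG,Qu}.

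We settle the problem for radial solutions of \eqref{eq}, at every energy. Our main result is the following.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that every nonzero radial maximal life-span solution of \eqref{eq} has the following properties.

{\rm (i)} If $T_+=\infty$, then $E>0$ and $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$. Moreover, for all $t\ge M^{7/6}E^{-5/6}$,
\[
\|u(t)\|_{\Hc}^2\le C\big((ME)^{5/12}+(ME)^{7/8}\big),\qquad
MK(t)\le (ME)^{5/12}\exp\big(C(ME)^{7/12}\big).
\]

{\rm (ii)} If $T_+<\infty$, then $\|u(t)\|_{\Hc}\ge c\,|\log(T_+-t)|^{3/7}$ for $t$ close to $T_+$.

In particular, $u$ is forward global if and only if it is bounded in $\Hc$ on $[0,T_+)$.
\end{theorem}

Part (i) is the main point. To our knowledge it is the first such bound, without a restriction on the energy, for a focusing mass-supercritical NLS or Hartree equation. Part (ii) is a by-product of the proof. It is an analogue of the theorem of Merle and Rapha\"el \cite{MR} for the radial NLS; see \cite{Wa} for a class of Hartree type equations. For radial $H^1$ data it answers the global existence question of \cite{GMX}, with any finite constant in place of $\|\bar Q\|_{\Hc}$.

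The estimate behind Theorem \ref{main} also gives a global picture of the radial phase space.

\begin{theorem}[Stability of blow up]\label{stable}
The map $T_+:H^1_{\rm rad}\to(0,\infty]$ is continuous. In particular, the data which blow up in finite positive time form an open subset of $H^1_{\rm rad}$. Every ray $\{\lambda\phi:\lambda>0\}$, $0\ne\phi\in H^1_{\rm rad}$, contains data whose solution is forward global, bounded in $H^1$, and does not scatter.
\end{theorem}

Let $\mathcal A(M_0,E_0)$ be the set of radial data with $M\le M_0$ and $E\le E_0$ whose solution exists on $\R$ and has a precompact orbit in $H^1$.

\begin{theorem}[Compact attractor]\label{attr}
Each set $\mathcal A(M_0,E_0)$ is compact in $H^1$. For every forward global radial solution there is $u_+\in H^1$ such that
\[
\lim_{t\to\infty}\operatorname{dist}_{H^1}\big(u(t)-e^{it\Delta}u_+,\ \mathcal A(M,E)\big)=0.
\]
\end{theorem}

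\begin{remark}
The proof uses radial symmetry through Newton's theorem. Unlike \cite{GMX}, we assume that mass and energy are finite. We do not prove that $\mathcal A$ consists of solitary waves, and we do not determine the sharp scattering threshold in $L^\infty_t\Hc_x$.
\end{remark}

Theorem \ref{main}(i), Theorem \ref{stable} and Theorem \ref{attr} reduce to one interior estimate.

\begin{theorem}[Interior estimate]\label{interior}
Let $u$ be a radial solution on $[t_0-T,t_0+T]$, and put
\begin{equation}\label{Lambda}
\Lambda=E_+T^{1/2}+(M^2/T)^{7/10}.
\end{equation}
Then, with absolute constants,
\begin{equation}\label{key}
\int_{|t-t_0|\le T/2}\frac{K(t)+W(t)}{|t-t_0|^{1/2}}\dd t\lesssim\Lambda.
\end{equation}
Consequently $K(t_0)\le T^{-1/2}e^{C\Lambda}$ and $\|u(t_0)\|_{\Hc}^2\lesssim\Lambda^{5/7}+\Lambda^{3/2}$.
\end{theorem}

The scenario to be excluded is a solution which almost collapses at $t_0=0$ and then expands again. The weight $|t|^{-1/2}$ is critical for this purpose: local theory forces $K(t)\gtrsim\min\{K(0),|t|^{-1/2}\}$, so the integral in \eqref{key} controls $\log K(0)$.

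We use the virial identity with the vector field $x\,(t^2+\tau(|x|)^2)^{-1/4}$. Here $\tau(r)$ is a regularized free-fall time of the mass inside radius $r$ at time $0$. For $|t|\gg\tau$ this is the usual virial field multiplied by $|t|^{-1/2}$, and the potential energy appears with a good sign. For $|t|\ll\tau$ it appears with a bad sign. The two contributions have the same order at every scale, so neither can be treated as an error.

To compare them we follow the spheres which enclose a fixed mass, as in the classical theory of spherical gravitational collapse. By Newton's theorem the identity then splits into one-dimensional action integrals, one for each such shell, and a nonnegative quadratic form. We bound each action from below over all possible paths, and show that the sum of the lower bounds is positive. This comparison depends on numerical constants, which we therefore keep explicit. The only uncontrolled boundary term is at $t=0$, and it cancels when the two time directions are added.

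Section 2 collects preliminary estimates and the radial virial identity. The weight is constructed in Section 3. Section 4 treats a single shell, and Section 5 sums over shells to prove Theorem \ref{interior}. Theorems \ref{main} and \ref{stable} are proved in Section 6, and Theorem \ref{attr} in Section 7.

\section{Preliminaries}

\subsection{Notations}

We write $A\lesssim B$ if $A\le CB$ with an absolute constant, $\|\cdot\|_p$ for the norm of $L^p(\R^5)$, and $a_+=\max\{a,0\}$. The operators $P_N$ are the Littlewood--Paley projections. Decimals denote exact rational numbers.

\subsection{Consequences of the Duhamel formula}

The Hardy--Littlewood--Sobolev and Sobolev inequalities give $\|\Phi\|_5+\|\nabla\Phi\|_{5/2}\lesssim K$. Together with H\"older's inequality they yield
\begin{gather}
W\lesssim\|u\|_{\Hc}^2K,\qquad \|\nabla F(u)\|_{10/7}\lesssim K^{3/2},\label{nl1}\\
\|F(f)-F(g)\|_{10/7}\lesssim\big(\|\nabla f\|_2^2+\|\nabla g\|_2^2\big)\|f-g\|_2.\label{nl2}
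\end{gather}
By the endpoint Strichartz estimate \cite{KT} and \eqref{nl1}, there is an absolute $c>0$ such that
\begin{equation}\label{doubling}
u\text{ exists and }K(t')\le4K(t)\quad\text{for }|t'-t|\le cK(t)^{-2}.
\end{equation}

\begin{lemma}\label{trace}
Let $u$ be a solution on $[0,T]$ and let $\mathcal I=\int_0^Tt^{-1/2}(K+W)\dd t$. Then
\[
\log\big(1+TK(0)^2\big)\lesssim\mathcal I,\qquad
\|u(0)\|_{\Hc}^2\lesssim MT^{-1/2}+\mathcal I+\mathcal I^{3/2}.
\]
\end{lemma}

\begin{proof}
We may assume $u\neq0$. By \eqref{doubling}, $K(t)\gtrsim(t+K(0)^{-2})^{-1/2}$. This gives the first bound.

Since $-\Delta\Phi$ is a constant multiple of $|u|^2$, we have $\|\Phi\|_{10/3}^2\lesssim\|\nabla\Phi\|_2^2\lesssim W$. By Bernstein's inequality,
\[
\|P_NF(u)\|_2\lesssim N^{3/4}\|F(u)\|_{20/13}\le N^{3/4}\|\Phi\|_{10/3}^{1/2}\|\Phi^{1/2}u\|_2\lesssim (NW)^{3/4}.
\]
For dyadic $N\ge T^{-1/2}$ put $\kappa_N=N\int_0^{N^{-2}}(K+W)\dd t$, so that $\sum\kappa_N\lesssim\mathcal I$. Averaging the Duhamel formula over $[0,N^{-2}]$ gives
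\[
\|P_Nu(0)\|_2\le\int_0^{N^{-2}}\big(N^2\|P_Nu\|_2+\|P_NF(u)\|_2\big)\dd t\lesssim N^{-1/2}\big(\kappa_N^{1/2}+\kappa_N^{3/4}\big).
\]
Square, multiply by $N$ and sum. The frequencies below $T^{-1/2}$ contribute $O(MT^{-1/2})$.
\end{proof}

\subsection{The radial virial identity}

From here through Section 5, $u$ is a nonzero radial solution with data in $\bigcap_kH^k$, unless stated otherwise. Let $r=|x|$ and
\[
w=(2|\mathbb S^4|)^{1/2}r^2u,\quad \alpha=|w|,\quad \rho=\alpha^2,\quad j=2\operatorname{Im}(\bar ww_r),\quad m(t,r)=\int_0^r\rho\dd r'.
\]
Thus $m$ is twice the mass in the ball of radius $r$. Put $v=j/\rho$, with $v=0$ where $\rho=0$. Newton's theorem gives
\begin{equation}\label{newton}
\Phi_r=-\frac{3m}{2r^4},\qquad 0\le\Phi\le\frac M{r^3},\qquad 4W=\int_0^\infty\frac m{r^3}\,\rho\dd r.
\end{equation}
The equation becomes $iw_t+w_{rr}-2r^{-2}w+\Phi w=0$. Hence
\[
m_t=-j,\qquad j_t=-\big(4|w_r|^2-\rho_{rr}\big)_r+\Big(\frac8{r^3}-\frac{3m}{r^4}\Big)\rho.
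\]
Almost everywhere, $4|w_r|^2=4\alpha_r^2+\rho v^2$. Define
\[
\mathcal Q[X]=\int_0^\infty\big(4X_r\alpha_r^2+2X_{rr}\alpha\alpha_r+8r^{-3}X\alpha^2\big)\dd r.
\]
Let $X(t,r)$ be a $C^2$ function such that $X$, $X_t$, $X/r$, $X_r$ and $rX_{rr}$ are bounded locally uniformly in $t$. Integration by parts gives
\begin{equation}\label{virial}
\frac{\mathrm d}{\mathrm dt}\int_0^\infty Xj\dd r=\int_0^\infty\Big(X_tv+X_rv^2-\frac{3mX}{r^4}\Big)\rho\dd r+\mathcal Q[X].
\end{equation}
Since $8K=\int v^2\rho\dd r+\mathcal Q[r]$, we also have
\begin{equation}\label{energy}
16E=\int_0^\infty\Big(v^2-\frac{2m}{r^3}\Big)\rho\dd r+\mathcal Q[r].
\end{equation}

\subsection{Mass shells}

\begin{lemma}\label{shells}
For almost every $\mu\in(0,2M)$, the equation $m(t,R)=\mu$ defines a smooth positive function $R=R_\mu(t)$ on the whole life-span, and $\dot R_\mu=v(t,R_\mu)$. For each $t$ and each integrable integrand,
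\[
\int_0^\infty f(r,v,m)\rho\dd r=\int_0^{2M}f(R_\mu,\dot R_\mu,\mu)\dd\mu.
\]
\end{lemma}

\begin{proof}
The function $m$ is smooth and has gradient $(-j,\rho)$, which vanishes wherever $\rho=0$. By Sard's theorem, $\rho>0$ on the level set $\{m=\mu\}$ for almost every $\mu$. As $m$ is nondecreasing in $r$ from $0$ to $2M$, such a level set is a graph over the time axis. The implicit function theorem gives its smoothness and the formula for $\dot R_\mu$. The last identity is the substitution $\mu=m(t,r)$.
\end{proof}

\section{Construction of the weight}

In this section and in Section 5, a prime on a function of $r$ denotes the derivative in $z=\log r$. Put $b=m(0,r)/r$. By Hardy's inequality $b\lesssim\min\{K(0)r,M/r\}$. In the spirit of frequency envelopes, define
\[
G(z)=\frac{21}{10}\int_\R e^{-\frac7{20}|z-z_1|}\,b(z_1)^{7/4}\dd z_1,\qquad \Gamma=\int_\R G\dd z,\qquad \sigma=\frac{G'}G,
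\]
and
\[
\tau=\frac14r^2G^{-2/7},\qquad \nu=\frac{\tau'}\tau=2-\frac27\sigma,\qquad y=\frac{m(0,r)\tau^2}{r^5}=\frac b{16G^{4/7}}.
\]

\begin{lemma}\label{env}
We have $0\le y\le\frac1{16}$, $|\sigma|\le0.35$, $1.9\le\nu\le2.1$ and $|\nu'|\le0.42$. Moreover $\sup G\le\Gamma$ and
\begin{equation}\label{moment}
\int_\R Gy^{7/4}\dd z=\frac\Gamma{1536}.
\end{equation}
\end{lemma}

\begin{proof}
Since $m$ is nondecreasing, $b(z_1)\ge e^{-(z_1-z)}b(z)$ for $z_1\ge z$. As $\frac7{20}+\frac74=\frac{21}{10}$, this gives $G\ge b^{7/4}$, that is, $y\le\frac1{16}$.

The definition of $G$ gives $|G'|\le0.35G$ and $G''=0.35^2(G-12b^{7/4})$. Thus $\sup G\le\int|G'|\dd z\le\Gamma$ and
\[
|\sigma'|=\big|0.35^2-\sigma^2-1.47\,b^{7/4}/G\big|\le1.47.
\]
The bounds on $\nu$ and $\nu'$ follow. Finally, $\Gamma=12\int b^{7/4}\dd z$ and $Gy^{7/4}=b^{7/4}/128$.
\end{proof}

For $t\ge0$ let
\[
X(t,r)=\frac r{(t^2+\tau^2)^{1/4}},\qquad \Theta(t)=\int_0^\infty Xj\dd r=4\operatorname{Im}\int_{\R^5}X\bar uu_r\dd x.
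\]
We have $r|X_r|\le X\le2\Gamma^{1/7}$. Multiplication by $Xx_k/|x|$ therefore has norm $O(\Gamma^{1/7})$ on $L^2$ and, by Hardy's inequality, on $\dot H^1$. By interpolation the same holds on $\Hc$. Using Young's inequality,
\begin{equation}\label{theta}
|\Theta(t)|\le C\Gamma^{1/7}\|u(t)\|_{\Hc}^2\le\frac\Gamma{800}+C'\|u(t)\|_{\Hc}^{7/3}.
\end{equation}

For $t>0$ introduce
\[
\zeta=\Big(1+\frac{\tau^2}{t^2}\Big)^{-1/4}\in(0,1),\qquad p=1-\zeta+\frac\nu2(\zeta-\zeta^5).
\]
Then
\begin{equation}\label{derivs}
X=rt^{-1/2}\zeta,\qquad \zeta'=-\frac\nu2(\zeta-\zeta^5),\qquad X_r=t^{-1/2}(1-p),\qquad X_t=-\frac12rt^{-3/2}\zeta^5.
\end{equation}

\begin{lemma}\label{positive}
Let $\eta=\frac{17}{16}-\zeta$. Then $\mathcal Q[r\eta]\ge0$ for every $t>0$.
\end{lemma}

\begin{proof}
Write $\alpha=r^{1/2}\omega$. Then $\omega\in H^1(\R,\mathrm dz)$ and
\[
\mathcal Q[r\eta]=\int_\R\big[4(\eta+\eta')\omega'^2+(4\eta+6\eta'+2\eta'')\omega\omega'+(9\eta+2\eta'+\eta'')\omega^2\big]\dd z.
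\]
After subtracting $\big((2\eta-\eta')\omega^2\big)'$, the integrand is
\[
4(\eta+\eta')\omega'^2+2(4\eta'+\eta'')\omega\omega'+(9\eta+2\eta'')\omega^2.
\]
Both $\eta$ and $\eta'$ are positive. With $\theta=\eta'/\eta$ and $k=\eta''/\eta'$, this quadratic form is nonnegative provided that
\begin{equation}\label{disc}
(16+k^2)\theta^2-(36+8k)\theta-36\le0.
\end{equation}
Since $3\zeta-\zeta^5\le\frac{12}5(\frac35)^{1/4}<\frac{17}8$, we have $\zeta-\zeta^5\le2\eta$. Hence $0\le\theta\le2.1$. By Lemma \ref{env},
\[
k=\frac{\nu'}\nu+\frac\nu2(5\zeta^4-1)\in[-1.3,4.5].
\]
The left side of \eqref{disc} is convex in each variable, so it suffices to check the corners of this rectangle. It equals $-36$ for $\theta=0$. For $\theta=2.1$ it is less than $-11$ at $k=-1.3$ and less than $-27$ at $k=4.5$.
\end{proof}

Put $c_0=\frac{32}{15}=\frac{17}8+\frac1{120}$ and define the Lagrangian
\begin{equation}\label{lagr}
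\mathcal L(t,r,v,\mu)=t^{-1/2}\Big[\Big(p+\frac1{16}\Big)v^2+\frac{\zeta^5r}{2t}\,v+(3\zeta-c_0)\frac\mu{r^3}\Big].
\end{equation}

\begin{proposition}\label{reduction}
If $u$ exists on $[0,T]$, then
\[
\frac1{30}\int_0^T\frac{W}{t^{1/2}}\dd t+\int_0^{2M}\!\!\int_0^T\mathcal L(t,R_\mu,\dot R_\mu,\mu)\dd t\dd\mu\le34ET^{1/2}+\Theta(0)-\Theta(T).
\]
\end{proposition}

\begin{proof}
Multiply \eqref{energy} by $\frac{17}{16}t^{-1/2}$ and subtract \eqref{virial}. By \eqref{newton} and \eqref{derivs},
\[
17t^{-1/2}E-\frac{\mathrm d\Theta}{\mathrm dt}=\int_0^\infty\mathcal L(t,r,v,m)\rho\dd r+\frac1{30}t^{-1/2}W+t^{-1/2}\mathcal Q[r\eta].
\]
We have $|X_t|\le\frac12t^{-1/2}r/\tau\le2t^{-1/2}\Gamma^{2/7}/r$, and $\int|j|r^{-1}\dd r\lesssim K$ by Hardy's inequality. Hence $\mathcal L\rho$ is integrable on $(0,T)\times(0,\infty)$. Since $X$ is bounded, $\Theta$ is continuous at $t=0$. Now integrate in time and apply Lemmas \ref{positive} and \ref{shells}.
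\end{proof}

\section{The action of a single shell}

The estimate of this section holds for arbitrary paths. The only property of $\tau$ that it uses is $1.9\le\nu\le2.1$. Let
\begin{equation}\label{J}
J(y)=0.787\,y^{2/5}-\frac5{48}-\frac74\,y.
\end{equation}

\begin{proposition}\label{action}
Let $R\in C^1([0,T];(0,\infty))$ and $\mu>0$. Put $R_0=R(0)$ and $\tau_0=\tau(R_0)$, and assume $y:=\mu\tau_0^2R_0^{-5}\le\frac1{16}$. Then
\[
\int_0^T\mathcal L(t,R,\dot R,\mu)\dd t\ge R_0^2\tau_0^{-3/2}J(y)-2\mu^{2/5}T^{-7/10}.
\]
\end{proposition}

\begin{proof}
Measure $r$ in units of $R_0$, and $t$ and $\tau$ in units of $\tau_0$. Both sides then acquire the same factor, so we may assume $R_0=\tau(1)=1$ and $\mu=y$. In particular
\begin{equation}\label{tau}
\tau\le r^{1.9}\quad(r\le1),\qquad 1\le\tau\le r^{2.1}\quad(r\ge1).
\end{equation}
Write $g=\zeta^5$ and $s=(1-g)^{1/2}$. We have $p=s^2+\frac{\nu-2}2(\zeta-\zeta^5)$ and $0\le\zeta-\zeta^5\le\frac45s^2$. Therefore
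\begin{equation}\label{p}
p\ge0.96\,s^2,\qquad\text{and}\qquad p\ge s^2\ \text{ where }\nu\ge2.
\end{equation}
Split the Lagrangian as
\[
\mathcal L=\mathcal L_0+\frac{v^2}{16\,t^{1/2}}-yV,\qquad
\mathcal L_0=\frac{pv^2}{t^{1/2}}+\frac{grv}{2t^{3/2}},\qquad V=\frac{c_0-3\zeta}{t^{1/2}r^3}.
\]
Let $t_1=3^{2/3}$ and
\[
\psi_1=\frac{5t^{3/2}}{5t^{3/2}+12\tau^{3/2}},\qquad \psi_2=\frac{5t^{3/2}}{t^{3/2}+12}.
\]
Put $\psi=\max\{\psi_1,\psi_2\}$ for $t\le t_1$, and $\psi=1$ for $t\ge t_1$. This is continuous, because $\psi_2(t_1)=1$. We add to $\mathcal L$ the derivative along the path of
\[
S(t,r)=-\frac14r^2t^{-3/2}\psi.
\]
The function $S(t,R(t))$ is negative, is locally Lipschitz on $(0,T]$, and tends to $-\frac5{48}$ as $t\to0$. Denoting its derivative by $\dot S$, we get
\begin{equation}\label{addS}
\int_0^T\mathcal L\dd t\ge-\frac5{48}+\int_0^T(\mathcal L+\dot S)\dd t.
\end{equation}

\medskip
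\noindent{\bf Step 1:} $\mathcal L_0+\dot S\ge0$ for almost every $t\le t_1$.

Let $q=(t/\tau)^{1/2}$. By Bernoulli's inequality and the definition of $\psi_1$,
\[
g\le\frac{q^4}{q^4+1.25},\qquad s^2\ge\frac1{1+0.8q^4},\qquad 1-\psi_1=\frac1{1+\frac5{12}q^3}.
\]
We also use the following observation, which comes from $g=1-s^2$:
\begin{equation}\label{obs}
\text{if }0<\psi\le1\text{ and }1-\psi\le s,\quad\text{then}\quad -s\le\frac g\psi-1\le1-\psi.
\end{equation}

Suppose first that $q\ge1.2$. The function $0.95^2(1+\frac5{12}q^3)^2-1-0.8q^4$ exceeds $0.01$ at $q=1.2$. Its derivative is $q^2[2.25625(1+\frac5{12}q^3)-3.2q]$, and the bracket is positive and increasing for $q\ge1.2$. Hence $1-\psi_1\le0.95s$. By \eqref{obs}, also $g/\psi_1-1\le0.95s$.

Suppose next that $q\le1.2$. Then $\frac56+\frac{25}{144}q^3\ge0.8q$, which gives $1-\psi_1\le s$. Moreover $s\ge0.613$. Since $\max_{q>0}(2.4q-0.52q^4)=1.8(\frac{15}{13})^{1/3}<1.9$,
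\[
\frac g{\psi_1}-1\le\frac{q^4+2.4q}{q^4+1.25}-1\le0.52\le0.85s.
\]

In both cases $D:=g/\psi_1-1+\frac34\nu(1-\psi_1)$ satisfies $-s\le D\le0.95(1+\frac34\nu)s$. The upper bound is at most $2.375s$ if $\nu\le2$, and at most $2.447s$ in general. By \eqref{p}, $D^2\le6p$. Where $\psi=\psi_1$, we therefore have
\[
\mathcal L_0+S_t+S_rv=t^{-1/2}\Big[pv^2+\frac D2\,\frac{r\psi_1}t\,v+\frac38\Big(\frac{r\psi_1}t\Big)^2\Big]\ge0.
\]
Where $\psi=\psi_2$, we have $0\le1-\psi_2\le1-\psi_1\le s$. By \eqref{obs} and \eqref{p}, $(g/\psi_2-1)^2\le s^2\le\frac65p$. Thus
\[
\mathcal L_0+S_t+S_rv=t^{-1/2}\Big[pv^2+\frac12\Big(\frac g{\psi_2}-1\Big)\frac{r\psi_2}t\,v+\frac3{40}\Big(\frac{r\psi_2}t\Big)^2\Big]\ge0.
\]
At almost every time, $\dot S$ is the derivative of an active branch. This proves Step 1.

\medskip
\noindent{\bf Step 2:} With $T_1=\min\{T,t_1\}$,
\[
\int_0^{T_1}\Big(\frac{\dot R^2}{16\,t^{1/2}}-yV(t,R)\Big)\dd t\ge-\frac74\,y.
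\]

Hardy's inequality gives $\int_0^{T_1}t^{-1/2}\dot R^2\dd t\ge\frac9{16}\int_0^{T_1}t^{-5/2}(1-R)^2\dd t$. As $y\le\frac1{16}$, it suffices to bound
\[
\widetilde V(t,r)=V(t,r)-\frac9{16}t^{-5/2}(1-r)^2
\]
by a nonnegative function of $t$ whose integral over $(0,t_1)$ is at most $\frac74$. From \eqref{derivs},
\begin{equation}\label{Vr}
-V_r=\frac3{t^{1/2}r^4}\Big[c_0-3\zeta-\frac\nu2(\zeta-\zeta^5)\Big].
\end{equation}

\emph{Case $r\ge1$.} Let $V_*(t)=\sup_{r\ge1}V(t,r)\ge0$. For $t\le\frac14$ we have $\zeta\le\frac12$, so the bracket in \eqref{Vr} is positive. Hence $V_*(t)=V(t,1)\le c_0t^{-1/2}-3+\frac34t^2$, and
\[
\int_0^{1/4}V_*\dd t\le c_0-\frac34+\frac1{256}<1.388.
\]
For $t\ge\frac14$ we use $r^{-3}\le\tau^{-10/7}$, from \eqref{tau}. This gives
\[
V\le t^{-27/14}(c_0-3\zeta)_+\Big(\frac{\zeta^4}{1-\zeta^4}\Big)^{5/7}.
\]
On $(0,c_0/3)$ this function of $\zeta$ has a single critical point. It solves $4.05\zeta-1.05\zeta^5=c_0$ and lies in $(0.538,0.539)$. So the maximum is at most $0.5194\cdot0.0922^{5/7}<0.095$, and
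\[
\int_{1/4}^{t_1}V_*\dd t\le0.095\cdot\frac{14}{13}\big(4^{13/14}-3^{-13/21}\big)<0.319.
\]

\emph{Case $r\le0.7$.} Put $k_0=\frac9{16}(0.3)^2=0.050625$. Maximizing in $\zeta$, we find
\[
(c_0+k_0-3\zeta)\zeta^4\le\frac{256}{253125}(c_0+k_0)^5<0.0503<k_0.
\]
By \eqref{tau}, $r^{-3}\le\tau^{-2}$. Hence
\[
V\le t^{-5/2}(c_0-3\zeta)_+\frac{\zeta^4}{1-\zeta^4}\le k_0t^{-5/2},
\]
and so $\widetilde V\le0$.

\emph{Case $0.7\le r\le1$.} The bracket in \eqref{Vr} is at most $c_0-(3.95\zeta-0.95\zeta^5)$, which is negative for $0.57\le\zeta\le1$. If $\zeta\le0.57$, then $\tau\le1$ gives $\sqrt t\le\zeta(1-\zeta^4)^{-1/4}\le1.03\zeta$. In that case $3.95\zeta-0.95\zeta^5\ge3.84\zeta\ge3.7\sqrt t$. Thus the bracket is always at most
\[
\beta(t)=(c_0-3.7\sqrt t)_+.
\]
With $d=1-r\le0.3$ we have $r^{-3}-1\le3d+11.3d^2$. Also
\[
11.3\,t^2\beta\le11.3\,\frac{c_0}5\Big(\frac{4c_0}{18.5}\Big)^4<0.22<\frac9{16}-\frac13.
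\]
Integrating \eqref{Vr} from $r$ to $1$, we obtain
\[
\widetilde V\le V(t,1)+3t^{-1/2}\beta d-\frac13t^{-5/2}d^2\le V_*+\frac{27}4t^{3/2}\beta^2.
\]
Finally,
\[
\frac{27}4\int_0^\infty t^{3/2}\beta^2\dd t=\frac9{70}\,\frac{c_0^7}{3.7^5}<0.038.
\]

In all three cases $\widetilde V\le V_*+\frac{27}4t^{3/2}\beta^2$. Since $1.388+0.319+0.038<\frac74$, Step 2 follows.

\medskip
\noindent{\bf Step 3:} $\mathcal L+\dot S\ge0.92\,y^{2/5}t^{-17/10}$ for $t>t_1$.

Here $S=-\frac14r^2t^{-3/2}$. Put $Y=yt^2r^{-5}$. Minimizing in $v$ and using \eqref{p}, we get
\[
\mathcal L+S_t+S_rv\ge r^2t^{-5/2}B,\qquad B=\frac38-\frac{1-\zeta^5}{15}+(3\zeta-c_0)Y.
\]
Since $r^2t^{-5/2}Y^{2/5}=y^{2/5}t^{-17/10}$, we must show that $B\ge0.92\,Y^{2/5}$. By \eqref{tau}, $\tau^2/t^2\le t_1^{-2}<\frac14$ if $r\le1$, and $\tau^2/t^2\le y/Y$ if $r\ge1$. In either case
\[
\frac{\tau^2}{t^2}\le\max\Big\{\frac14,\frac1{16Y}\Big\}.
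\]

If $Y\ge\frac14$, then $\zeta\ge\zeta_*:=(\frac45)^{1/4}>0.9457$. The weighted arithmetic-geometric mean inequality gives
\[
B\ge0.3587+0.703Y\ge\Big(\frac{0.3587}{0.6}\Big)^{3/5}\Big(\frac{0.703}{0.4}\Big)^{2/5}Y^{2/5}\ge0.92\,Y^{2/5}.
\]

If $Y\le\frac14$, we bound the convex function $(1+x)^{-1/4}$ below by its tangent at $x=\frac14$. This gives $\zeta\ge\zeta_*\big(1.05-\frac1{80Y}\big)$. Also $1-\zeta^5\le\frac54(1-\zeta^4)\le\frac54(1+16Y)^{-1}$. Hence
\[
B\ge0.3395+0.845Y-\min\Big\{\frac1{15},\frac1{12(1+16Y)}\Big\}.
\]
On $[0,\frac1{16}]$ the function $0.92Y^{2/5}-0.845Y$ is increasing and at most $0.251$, which is less than $0.3395-\frac1{15}$. On $[\frac1{16},\frac14]$ we use $0.92Y^{2/5}\le0.29+0.967Y$, which comes from the tangent at $Y=\frac15$. It remains to note that
\[
0.0495-0.122Y-\frac1{12(1+16Y)}
\]
is concave and is positive at $Y=\frac1{16}$ and at $Y=\frac14$. This proves Step 3.

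\medskip
Inserting the three steps into \eqref{addS} gives
\[
\int_0^T\mathcal L\dd t\ge-\frac5{48}-\frac74y+\frac{92}{70}\,y^{2/5}\big(t_1^{-7/10}-T^{-7/10}\big).
\]
This also holds for $T<t_1$, since the last term is then negative. As $\frac{92}{70}\,3^{-7/15}>0.787$, the proposition follows.
\end{proof}

\section{The interior estimate}

\subsection{Summation over shells}

The function $J$ is negative near $y=0$. The normalization \eqref{moment} ensures that the shells with larger $y$ outweigh this loss.

\begin{lemma}\label{sum}
With $y=y(r)$ as in Section $3$,
\[
\Sigma:=\int_0^\infty r^2\tau^{-3/2}J(y)\,\rho(0,r)\dd r\ge\frac\Gamma{400}.
\]
\end{lemma}

\begin{proof}
We have $r^2\tau^{-3/2}=8G^{3/7}/r$ and $m(0,r)=16rG^{4/7}y$. Hence
\[
\Sigma=128\int_\R GJ(y)\Big(y'+y+\frac47\sigma y\Big)\dd z.
\]
Integrate the term containing $y'$ by parts. There are no boundary terms, since $y$ is bounded and $G\to0$ at $\pm\infty$. We obtain $\Sigma=128\int GH_\sigma(y)\dd z$, where
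\[
H_\sigma(y)=y\Big[0.787\Big(1-\frac\sigma7\Big)y^{2/5}-\frac5{48}\Big(1-\frac{3\sigma}7\Big)-\frac74\Big(1+\frac\sigma{14}\Big)y\Big].
\]
At the extreme values of $\sigma$ we have $H_{\pm0.35}(y)\ge0.36y^{7/4}+yh_\pm(y)$, with
\begin{align*}
h_-(y)&=0.826y^{2/5}-0.12-1.71y-0.36y^{3/4},\\
h_+(y)&=0.747y^{2/5}-0.0886-1.794y-0.36y^{3/4}.
\end{align*}
Let $y_-=0.021$ and $y_+=0.01$. The bounds
\[
\begin{array}{c|ccc}
y&0.01&0.021&1/16\\\hline
y^{2/5}\ge&0.1584&0.2132&0.3298\\
y^{3/4}\le&0.0317&0.0552&0.125
\end{array}
\]
show that $h_\pm(y_\pm)>0$ and $h_\pm(\frac1{16})>0$. Both $h_\pm$ are concave functions of $y^{2/5}$. Therefore
\[
h_\pm(y)\ge h_\pm(0)\big(1-(y/y_\pm)^{2/5}\big)_+\qquad\text{on }[0,\tfrac1{16}].
\]
Since $\max_{x\ge0}x(1-x^{2/5})=\frac27(\frac57)^{5/2}<\frac18$, it follows that
\[
yh_-(y)\ge-0.000315,\qquad yh_+(y)\ge-0.000111.
\]
As $H_\sigma$ is affine in $\sigma$, we conclude that
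\[
H_\sigma(y)\ge0.36y^{7/4}-0.000213+0.000102\,\frac\sigma{0.35}\qquad\text{for }|\sigma|\le0.35.
\]
Now $\int G\sigma\dd z=\int G'\dd z=0$. By \eqref{moment},
\[
\Sigma\ge(0.03-0.027264)\,\Gamma\ge\frac\Gamma{400}.\qedhere
\]
\end{proof}

By Lemma \ref{env}, Proposition \ref{action} applies to almost every shell $R_\mu$. Combining it with Proposition \ref{reduction}, Lemma \ref{shells} at $t=0$ and Lemma \ref{sum}, we arrive at
\begin{equation}\label{master}
\frac1{30}\int_0^T\frac{W}{t^{1/2}}\dd t+\frac\Gamma{400}\le34ET^{1/2}+CM^{7/5}T^{-7/10}+\Theta(0)-\Theta(T).
\end{equation}

\begin{proposition}[One-sided estimate]\label{oneside}
Every radial $H^1$ solution on $[0,T]$ satisfies, with $\Lambda$ as in \eqref{Lambda},
\[
\int_0^T\frac{K+W}{t^{1/2}}\dd t\lesssim\Lambda+\|u(0)\|_{\Hc}^{7/3}+\|u(T)\|_{\Hc}^{7/3}.
\]
\end{proposition}

\begin{proof}
For smooth data, insert \eqref{theta} into \eqref{master} and use $K\le W+2E_+$. The general case follows by approximation and Theorem \ref{local}.
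\end{proof}

\subsection{Proof of Theorem \ref{interior}}

By translation, scaling and approximation, we may assume that $t_0=0$, $T=1$, and that $u$ is smooth and nonzero. Then $\Lambda=E_++M^{7/5}$.

The solution $\bar u(-t)$ has the same $m(0,\cdot)$ as $u$. Hence it has the same weight $X$ and the same $\Gamma$, while its value of $\Theta(0)$ has the opposite sign. Apply \eqref{master} to both solutions on $[0,s]$, where $\frac12\le s\le1$, and add. The terms $\Theta(0)$ cancel. By \eqref{theta}, the function $A(s)=\int_{-s}^s|t|^{-1/2}W\dd t$ satisfies
\[
A(s)\lesssim\Lambda+\|u(s)\|_{\Hc}^{7/3}+\|u(-s)\|_{\Hc}^{7/3}.
\]
Moreover,
\[
\|u(\pm s)\|_{\Hc}^4\le MK(\pm s)\le\Lambda^{5/7}\Big(\frac{\mathrm dA}{\mathrm ds}+2\Lambda\Big).
\]
Thus the nondecreasing function $a=A/\Lambda$ obeys
\[
a\le C_1+C_1\Big(\frac{\mathrm da}{\mathrm ds}\Big)^{7/12}\qquad\text{on }[\tfrac12,1],
\]
with an absolute constant $C_1$. If $a(\frac12)>2C_1$, then $\mathrm da/\mathrm ds\ge(a/2C_1)^{12/7}$ on this whole interval. Integrating gives $a(\frac12)^{-5/7}\ge\frac5{14}(2C_1)^{-12/7}$. In either case $a(\frac12)\lesssim1$.

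Since $K\le W+2E_+$, this proves \eqref{key}. The two pointwise bounds follow from Lemma \ref{trace}, because $MT^{-1/2}\le\Lambda^{5/7}$. \qed

\section{No infinite-time blow up}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Suppose that $E\le0$. Apply Theorem \ref{interior} with $T=t_0\to\infty$. Then $\Lambda\to0$, so $\|u(t_0)\|_{\Hc}\to0$. By \eqref{nl1}, $W(t_0)<K(t_0)$ for large $t_0$, which contradicts $E\le0$.

Thus $E>0$. Choose $T=M^{7/6}E^{-5/6}$, for which
\[
\Lambda=2(ME)^{7/12},\qquad MT^{-1/2}=(ME)^{5/12}.
\]
Theorem \ref{interior} gives the stated bounds at every time $t_0\ge T$. On $[0,T]$ the solution is bounded by continuity.

(ii) Let $T_+/2<t<T_+$. Apply Proposition \ref{oneside} and Lemma \ref{trace} to the solution $s\mapsto\bar u(t-s)$ on $[0,t]$. This gives
\[
\log\big(1+tK(t)^2\big)\le C(u_0)+C\|u(t)\|_{\Hc}^{7/3}.
\]
By \eqref{doubling}, $K(t)^2\gtrsim(T_+-t)^{-1}$. The lower bound follows.
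\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Lower semicontinuity of $T_+$ is part of Theorem \ref{local}. If upper semicontinuity failed, there would be radial data $u_{0,n}\to u_0$ and a number $\delta$ with
\[
T_0:=T_+(u_0)<\infty,\qquad 0<\delta<T_0/2,\qquad T_+(u_{0,n})>T_0+\delta.
\]
Theorem \ref{interior} with $T=\delta$ bounds $\|\nabla u_n(t)\|_2$ uniformly in $n$ and in $t\in[T_0/2,T_0)$. The bound passes to $u$, which contradicts the blow up criterion.

The blow-up data and the scattering data are therefore disjoint open sets. The function $\lambda\phi$ belongs to the second set for small $\lambda$. For large $\lambda$ it has negative energy, so it belongs to the first. Since a ray is connected, it contains a point in neither set. The corresponding solution is bounded by Theorem \ref{main}.
\end{proof}

\section{The compact attractor}

With the $H^1$ bound in hand, we can use the double Duhamel argument of Tao \cite{T07}. It is short here, because Newton's theorem localizes the nonlinearity. In this section $\langle\cdot,\cdot\rangle$ is the inner product of $H^1$.

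For radial $f$ with $\|f\|_{H^1}\le L$, the estimates \eqref{nl1}, \eqref{nl2} and \eqref{newton} give
\begin{equation}\label{tight}
\|F(f)\|_{W^{1,1}}+\|F(f)\|_{W^{1,10/7}}\lesssim L^3,\qquad \|F(f)\|_{W^{1,1}(|x|>R)}\lesssim L^3R^{-1/2}\quad(R\ge1).
\end{equation}
For a radial solution bounded by $L$ in $H^1$ on $(-T,\infty)$, where $T\le\infty$, put
\[
D^+u=i\int_0^\infty e^{-is\Delta}F(u(s))\dd s,\qquad D_T^-u=-i\int_{-T}^0e^{-is\Delta}F(u(s))\dd s.
\]
These integrals converge weakly in $H^1$. Indeed, their truncations are bounded by $2L$ by the Duhamel formula, and they converge against Schwartz functions by \eqref{tight} and the dispersive estimate. In particular $e^{-it\Delta}u(t)\rightharpoonup u_+:=u(0)-D^+u$ as $t\to\infty$.

\begin{lemma}\label{double}
Let $u_n$ be radial solutions on $(-T_n,\infty)$ which are bounded by $L$ in $H^1$, where $T_n\le\infty$ and $T_n\to\infty$. Along a subsequence there is a solution $U$ on $\R$ such that $u_n(t)\rightharpoonup U(t)$ for every $t$, and
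\[
D^+u_n\rightharpoonup D^+U,\qquad D^-_{T_n}u_n\rightharpoonup D^-_\infty U,\qquad \langle D^+u_n,D^-_{T_n}u_n\rangle\to\langle D^+U,D^-_\infty U\rangle.
\]
\end{lemma}

\begin{proof}
The derivatives $\partial_tu_n$ are bounded in $H^{-1}$. So a subsequence converges weakly in $H^1$ at every time. By radial compactness, it converges strongly in $L^q$ for $2<q<\frac{10}3$. Hence $F(u_n(t))\rightharpoonup F(U(t))$ in $W^{1,10/7}$, and the limit $U$ satisfies the Duhamel formula. It is continuous in $H^1$ by the Strichartz estimate. The two weak limits now follow by testing against Schwartz functions and dominated convergence.

Next,
\[
\langle D^+u_n,D^-_{T_n}u_n\rangle=-\int_0^\infty\!\!\int_{-T_n}^0\big\langle e^{i(s'-s)\Delta}F(u_n(s)),F(u_n(s'))\big\rangle\dd s'\dd s.
\]
By \eqref{tight} and the dispersive estimates, the integrand is $O\big(L^6\min\{|s-s'|^{-1},|s-s'|^{-5/2}\}\big)$. This bound is integrable on the quadrant.

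Fix $s\ne s'$. By \eqref{tight}, both spatial integrations can be restricted to a large ball with an error that is small uniformly in $n$. The restricted propagator has a continuous kernel, so it is compact from $L^{10/7}$ to $L^{10/3}$. The integrand therefore converges pointwise, and dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attr}]
Let $\mathcal A'$ be the set of radial data with $M\le M_0$ and $E\le E_0$ whose solution $U$ exists on $\R$ and satisfies $e^{-it\Delta}U(t)\rightharpoonup0$ as $t\to\pm\infty$. This set is invariant under the flow. By Theorem \ref{interior} with $T=1$, it is bounded in $H^1$. The condition at infinity says exactly that $D^+U=D^-_\infty U=U(0)$.

Let $u_n(0)\in\mathcal A'$, and apply Lemma \ref{double} with $T_n=\infty$. The limit satisfies $D^+U=D^-_\infty U=U(0)$, and $\|u_n(0)\|_{H^1}\to\|U(0)\|_{H^1}$. Thus $u_n(0)\to U(0)$ strongly and $U(0)\in\mathcal A'$. So $\mathcal A'$ is compact, and by invariance $\mathcal A'\subset\mathcal A(M_0,E_0)$. The reverse inclusion holds because $e^{-it\Delta}$ tends weakly to zero uniformly on compact sets.

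Now let $u$ be a forward global radial solution and let $t_n\to\infty$. By Theorem \ref{main}, Lemma \ref{double} applies to $u_n=u(t_n+\cdot)$ with $T_n=t_n$. Here
\[
D^+u_n=u(t_n)-e^{it_n\Delta}u_+,\qquad D^-_{t_n}u_n=u(t_n)-e^{it_n\Delta}u_0.
\]
Both sequences converge weakly to $U(0)$, so $D^+U=D^-_\infty U=U(0)$. Mass and energy are weakly lower semicontinuous on $H^1_{\rm rad}$. Hence $U(0)\in\mathcal A(M,E)$. Finally,
\[
\|D^+u_n\|_{H^1}^2-\langle D^+u_n,D^-_{t_n}u_n\rangle=\big\langle e^{-it_n\Delta}u(t_n)-u_+,\ u_0-u_+\big\rangle\to0.
\]
It follows that $u(t_n)-e^{it_n\Delta}u_+\to U(0)$ strongly in $H^1$ along the subsequence. Since the sequence $t_n$ was arbitrary, the theorem is proved.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AR} A. K. Arora and S. Roudenko, Threshold solutions for the Hartree equation, arXiv:2210.07344.
\bibitem{CG} D. Cao and Q. Guo, Divergent solutions to the 5D Hartree equations, arXiv:1101.2053.
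\bibitem{CazKG} T. Cazenave, Uniform estimates for solutions of nonlinear Klein--Gordon equations, J. Funct. Anal. 60 (1985).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{DR} T. Duyckaerts and S. Roudenko, Going beyond the threshold: scattering and blow-up in the focusing NLS equation, arXiv:1409.4821.
\bibitem{GMX} Y. Gao, C. Miao and G. Xu, Scattering for the focusing $\dot H^{1/2}$-critical Hartree equation with radial data, arXiv:0906.3382.
\bibitem{GaW} Y. Gao and Z. Wang, Below and beyond the mass-energy threshold: scattering for the Hartree equation with radial data in $d\ge5$, Z. Angew. Math. Phys. 71 (2020).
\bibitem{GW} Y. Gao and H. Wu, Scattering for the focusing $\dot H^{1/2}$-critical Hartree equation in energy space, Nonlinear Anal. 73 (2010).
\bibitem{GV} J. Ginibre and G. Velo, On a class of nonlinear Schr\"odinger equations with nonlocal interaction, Math. Z. 170 (1980).
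\bibitem{Gl} R. T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, J. Math. Phys. 18 (1977).
\bibitem{GI} S. Gustafson and T. Inui, Blow-up or grow-up for the threshold solutions to the nonlinear Schr\"odinger equation, arXiv:2209.04767.
\bibitem{HR} J. Holmer and S. Roudenko, Divergence of infinite-variance nonradial solutions to the 3d NLS equation, arXiv:0906.0203.
\bibitem{J} Q. Jia, Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data, arXiv:2608.20072.
\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{KM} C. E. Kenig and F. Merle, Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{MaR} Y. Martel and P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
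\bibitem{MR} F. Merle and P. Rapha\"el, Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations, Amer. J. Math. 130 (2008).
\bibitem{NS} K. Nakanishi and W. Schlag, Global dynamics above the ground state energy for the cubic NLS equation in 3D, Calc. Var. Partial Differential Equations 44 (2012).
\bibitem{OT} T. Ogawa and Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation, J. Differential Equations 92 (1991).
\bibitem{Qu} P. Quittner, Continuity of the blow-up time and a priori bounds for solutions in superlinear parabolic problems, Houston J. Math. 29 (2003).
\bibitem{T04} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation, arXiv:math/0309428.
\bibitem{T07} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, arXiv:math/0611402.
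\bibitem{Wa} S. Wang, On blow up for a class of radial Hartree type equations, arXiv:2204.06172.
\bibitem{Y} B. Yang, Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation, arXiv:2611.40675.
\end{thebibliography}

\end{document}
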